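# Instability of Stokes waves at every oblique McLean resonance and at large amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** Creedon, Nguyen and Strauss proved that small deep-water Stokes waves are transversely unstable near one resonance of order three. We prove instability at every resonance of every order $p\ge2$ with nonzero transverse wave number. The growth rate is $b_p|\varepsilon|^p(1+O(\varepsilon^2))$, where $b_p$ is an explicit finite sum of positive terms. We then remove the smallness assumption: every wave on the global Stokes branch, apart from a locally finite set of parameters, is unstable to co-periodic transverse perturbations. All but countably many are unstable at arbitrarily large transverse wave numbers. The proofs use no computer algebra.

## 1. Setting and results

### Stokes waves

The depth is infinite, gravity is $1$, the wavelength is $2\pi$, and $D=-i\partial$. A *Stokes wave* is a speed $c>0$ and a smooth, real, even, $2\pi$-periodic function $h(\xi)$ satisfying Babenko's equation, Bernoulli's law and the graph condition:

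$$(c^2|D|-1)h=h|D|h+\tfrac12|D|(h^2),\tag{1}$$

$$(c^2-2h)\big((1+|D|h)^2+h_\xi^2\big)=c^2,\qquad 1+|D|h>0.\tag{2}$$

The free surface $z=\eta(x)$ is parametrized by $Z(\xi)=x(\xi)+ih(\xi)$, where $x$ is odd and $x_\xi=1+|D|h$. The function $Z-\xi$ has only nonpositive frequencies. Hence $Z$ extends holomorphically to the half-plane $\{\xi+i\zeta:\zeta<0\}$, with $\operatorname{Re}Z'\ge\min x_\xi>0$, and maps it conformally onto the fluid. In the moving frame the complex potential is $-c(\xi+i\zeta)$. Put $J=|Z'|^2$.

We use two known facts; see [3] and [4, Theorem 9.1.1 and Chapters 10–11].

**Local branch.** The nontrivial even solutions of (1) near $(1,0)\in\mathbb R\times H^1$ are Stokes waves. They form a real-analytic curve, parametrized by the first cosine coefficient $\varepsilon$ of $h$, with $h=\varepsilon\cos\xi+O(\varepsilon^2)$. This parameter differs from that of [5] by $O(\varepsilon^3)$.

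**Global branch** (Buffoni–Dancer–Toland). There is a continuous curve of Stokes waves $[0,\infty)\ni s\mapsto(c_s,h_s)\in\mathbb R\times H^1$ which agrees with the local branch for small $s=\varepsilon$. Near each $s>0$ it becomes real-analytic after a homeomorphic change of parameter. It approaches the wave of extreme form as $s\to\infty$.

### The spectral problem

On the surface set
$$U=c\,x_\xi/J>0,\qquad a=1+(U\partial_x)^2\eta .$$
In Alinhac's good unknowns, linearized perturbations proportional to $e^{\lambda t+i\alpha y}$, $\alpha>0$, satisfy [5, §2.2]

$$\lambda u=\partial_x(Uu)+G_\alpha v,\qquad \lambda v=-au+U\partial_xv.\tag{3}$$

Here $G_\alpha v=(\varphi_z-\eta_x\varphi_x)|_{z=\eta}$, where $\varphi=\varphi_v$ is the decaying solution of $\Delta\varphi=\alpha^2\varphi$ in $\{z<\eta(x)\}$ with boundary value $v$. We impose
$$(u,v)(x+2\pi)=e^{2\pi ik}(u,v)(x),\qquad k\in\mathbb R .$$
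We call $\lambda$ an *eigenvalue* if there is a nonzero smooth solution, and *unstable* if $\operatorname{Re}\lambda>0$. The *co-periodic* case $k\in\mathbb Z$ is the problem studied in [5].

For $j\in\mathbb Z$ write
$$k_j=k+j,\qquad \Omega_j=(k_j^2+\alpha^2)^{1/2},\qquad \omega_j=\Omega_j^{1/2}.$$
At $\varepsilon=0$ the eigenvalues are $i(k_j\pm\omega_j)$. The *McLean curve* of order $p\ge2$ is
$$\mathcal M_p=\{(k,\alpha):\ \alpha>0,\ \omega_0+\omega_p=p\}.$$
On it there is a double eigenvalue $i\sigma_*$, with $\sigma_*=k+\omega_0=k+p-\omega_p$.

### Previous results

McLean [9] found instabilities near these curves numerically. Creedon, Nguyen and Strauss [5] proved instability, with rate of order $\varepsilon^3$, near the point of $\mathcal M_3$ with $k=-2$. They used computer algebra to show that the coupling coefficient is nonzero, and left open their higher resonances $k=-(m+1)$, $p=2m+1$, $m\ge2$. Transverse instability of small waves in finite depth is proved in [6] and [8].

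The strongest previous deep-water result is due to Berti, Maspero and Radakovic [2]. For every $p$ they bound the growth rate near $\mathcal M_p$ and reduce instability to the nonvanishing of an analytic function. They verify this criterion for $p=2$ and, using [5], for $p=3$ apart from at most finitely many points. For longitudinal perturbations ($\alpha=0$) in finite depth, instabilities of every order were obtained in [1].

All these theorems concern small amplitude. To my knowledge, transverse instability had not been proved for any $p\ge4$, nor for Stokes waves of large amplitude.

### New results

Define numbers $R_{nj}$, $n>j\ge0$, by induction on $n-j$:

$$R_{j+1,j}=\frac{2\alpha^2}{\Omega_{j+1}+\Omega_j-1},\qquad 
R_{nj}=\frac{\sum_{j<l<n}R_{nl}R_{lj}}{\Omega_n+\Omega_j-(n-j)}\quad(n\ge j+2).\tag{4}$$

They are positive, because $\Omega_n+\Omega_j>|k_n|+|k_j|\ge n-j$. On $\mathcal M_p$ put $\Delta_j=\Omega_j-(j-\omega_0)^2$ and

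$$\Gamma_p=\sum_{r=1}^p\ \sum_{0=j_0<j_1<\dots<j_r=p}\frac{R_{j_rj_{r-1}}\cdots R_{j_1j_0}}{\Delta_{j_1}\cdots\Delta_{j_{r-1}}},\qquad b_p=\frac{\Gamma_p}{2^{p+1}\sqrt{\omega_0\omega_p}}.\tag{5}$$

**Theorem 1.** *Let $p\ge2$ and let $(k_*,\alpha_*)$ be any point of $\mathcal M_p$. Then $b_p>0$ there. There is a disc about $i\sigma_*$ in which, for $(k,\alpha,\varepsilon)$ near $(k_*,\alpha_*,0)$, the eigenvalues of (3) are exactly*
$$\lambda_\pm=i\Sigma\pm\sqrt{\varepsilon^{2p}B^2-\rho^2}.$$
*The functions $\Sigma,B,\rho$ of $(k,\alpha,\varepsilon)$ are real-valued, analytic and even in $\varepsilon$, and*
$$\Sigma(k_*,\alpha_*,0)=\sigma_*,\qquad B(k_*,\alpha_*,0)=b_p,\qquad \rho(k,\alpha,0)=\tfrac12(\omega_0+\omega_p-p).$$
*In particular, for $k=k_*$ and small $\varepsilon\ne0$, the values of $\alpha$ near $\alpha_*$ with $\operatorname{Re}\lambda_+>0$ form an open interval within $O(\varepsilon^2)$ of $\alpha_*$. Its length is*
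$$\frac{8b_p|\varepsilon|^p}{\alpha_*(\omega_0^{-3}+\omega_p^{-3})}\,\big(1+O(\varepsilon^2)\big),$$
*and the maximal growth rate on it is $b_p|\varepsilon|^p(1+O(\varepsilon^2))$.*

Thus every resonance $m\ge1$ of [5] produces a co-periodic instability, with rate exactly of order $|\varepsilon|^{2m+1}$.

As a check, not used in the proofs, take $p=3$, $k=-2$, $\alpha^2\approx2.7275211$. Then (4)–(5) give $\Gamma_3\approx11.8420$ and $b_3\approx0.49476$, which is the value of $|b_{3,0}|$ in [5].

**Theorem 2.** *Fix $k\in\{0,\frac12\}$ and $\bar s>0$. There are constants $C,p_0$ such that for each integer $p\ge p_0$ with $p/2\in k+\mathbb Z$ there is a finite set $\mathcal E_p\subset[0,\bar s]$ with the following property. For every $s\in[0,\bar s]\setminus\mathcal E_p$, problem (3) for the wave $(c_s,h_s)$ has a real positive eigenvalue for all $\alpha$ in some nonempty open subinterval of $[p^2/C,\,Cp^2]$. Consequently:*

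1. *On every bounded parameter interval of the global branch, all but finitely many waves are unstable to co-periodic transverse perturbations.*
2. *For all but countably many $s>0$, the fixed wave $(c_s,h_s)$ is co-periodically unstable on a sequence of intervals of $\alpha$ tending to infinity.*

Both theorems concern spectral instability. We do not treat $\alpha=0$, and we do not know whether the exceptional sets contain any nontrivial wave.

The main new step is a Riccati equation for the highest harmonics of the Dirichlet–Neumann operator (Lemma 4). The use of highest Taylor–Fourier coefficients follows [1]. The constant-transport coordinate below is standard, and a cancellation of highest harmonics in it, corresponding to $A^\sharp=1$ in Lemma 3, appears in [7] for longitudinal perturbations. Lemma 6 adapts an argument of Rousset and Tzvetkov [11].

## 2. A scalar formulation

**Lemma 1** (Taylor sign condition). *For every Stokes wave, $a>0$.*

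*Proof.* Let $\Phi$ be the potential in the moving frame. The pressure $P=\frac12(c^2-|\nabla\Phi|^2)-z$ is periodic and superharmonic. It vanishes on the surface by (2) and tends to $+\infty$ as $z\to-\infty$. By Hopf's lemma, $P_z<0$ on the surface. The velocity there is $-U(1,\eta_x)$, so Euler's equation gives $-P_z=a$. ∎

Let $H^r_k$ be the Sobolev space with the above Bloch condition. Eliminating $u$ from (3) gives
$$L(\lambda)v:=-(\partial_x\circ U-\lambda)\,a^{-1}(U\partial_x-\lambda)v-G_\alpha v=0 .$$
We regard $L(\lambda):H^1_k\to H^{-1}_k$ as a sesquilinear form, and transport it as a form when we reparametrize the surface. By Green's formula, over one period,

$$\langle G_\alpha v,\tilde v\rangle=\iint\big(\nabla\varphi_v\cdot\nabla\overline{\tilde\varphi}+\alpha^2\varphi_v\overline{\tilde\varphi}\big)\tag{6}$$

for any Bloch $H^1$ extension $\tilde\varphi$ of $\tilde v$. Thus $L(\lambda)$ is Hermitian for $\lambda\in i\mathbb R$. By elliptic regularity, $G_\alpha:H_k^r\to H_k^{r-1}$ is bounded for $r\ge\frac12$.

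Introduce the coordinate
$$\tau(\xi)=\frac\nu c\int_0^\xi J\,d\xi',$$
with $\nu>0$ chosen so that $\tau(2\pi)=2\pi$. Then $U\partial_x=\nu\partial_\tau$, and in this coordinate

$$L(i\sigma)=(\nu D-\sigma)A^{-1}(\nu D-\sigma)-N,\qquad A=\frac{1+\nu^2\eta_{\tau\tau}}{x_\tau},\qquad N=x_\tau G_\alpha .\tag{7}$$

**Lemma 2.** *$L(\lambda)$ is Fredholm of index zero. Its kernel is nontrivial exactly when $\lambda$ is an eigenvalue. The eigenvalues are isolated.*

*Proof.* By Lemma 1, $L(\lambda)$ is a coercive operator plus a compact one. If $v\in H^r_k$, $r\ge1$, is in its kernel, the equation gives $v\in H_k^{r+1}$. So $v$ is smooth and yields a solution of (3).

For large real $\lambda$, the multiplier $(\nu\partial_\tau-\lambda)^{-1}$ has norm $O(\lambda^{-1/2})$ both from $H^{-1/2}_k$ to $L^2$ and from $L^2$ to $H_k^{1/2}$. A kernel element satisfies
$$v=-(\nu\partial_\tau-\lambda)^{-1}A(\nu\partial_\tau-\lambda)^{-1}Nv,$$
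and hence vanishes. The analytic Fredholm theorem finishes the proof. ∎

We use two standard tools.

**Analytic dependence.** Suppose that a flattening of the fluid turns the form in (6) into a real-analytic family $E_t$ of coercive Hermitian forms on a fixed $H^1$ space. Write $\varphi_v$ as a fixed extension of $v$ plus a corrector in $H^1_0$. The Lax–Milgram lemma shows that $v\mapsto\varphi_v$, and hence the Dirichlet–Neumann form on $H^{1/2}$, is analytic in $t$. Since $\partial_t\varphi_v\in H_0^1$,

$$\partial_t\langle G_\alpha v,v\rangle=(\partial_tE_t)(\varphi_v,\varphi_v).\tag{8}$$

**Schur complement.** Let $L$ depend analytically on parameters and be Hermitian at a base point. Let $\Pi$ be the $L^2$-orthogonal projection onto its kernel there, and $\Pi^\perp=1-\Pi$. Near the base point,
$$S=\Pi L\Pi-\Pi L\Pi^\perp(\Pi^\perp L\Pi^\perp)^{-1}\Pi^\perp L\Pi$$
is an analytic matrix with $\dim\ker S=\dim\ker L$. It is Hermitian whenever $L$ is. At the base point, $S=0$ and $\partial S=\Pi(\partial L)\Pi$.

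## 3. Highest harmonics

In Sections 3 and 4 we work on the local branch.

Call a $2\pi$-periodic function $f=\sum_r\varepsilon^rf_r(\tau)$ *graded* if it is holomorphic for small $|\varepsilon|$ and $|\operatorname{Im}\tau|$, and $f_r$ contains only the frequencies $-r,-r+2,\dots,r$. Its *top symbol* is the formal series
$$f^\sharp=\sum_{r\ge0}2^r\widehat{f_r}(r)\,T^r\in\mathbb C[[T]].$$
Thus $T$ stands for $\frac\varepsilon2e^{i\tau}$.

Graded functions form an algebra. It is closed under differentiation, averaging, mean-zero primitives of mean-zero functions, and composition with functions holomorphic near the constant $f_0$. The map $f\mapsto f^\sharp$ is an algebra homomorphism that respects such compositions, and
$$(\partial_\tau f)^\sharp=i\theta f^\sharp,\qquad\theta=T\partial_T .$$

Let $g$ be graded with $g_0=0$. Taylor's formula shows that $f(\tau+g)$ is graded, and that its top symbol vanishes if $f^\sharp=0$. The inverse of $\tau\mapsto\tau+g$ has the form $\tau+\tilde g$ with $\tilde g$ graded. Indeed, $\tilde g$ is holomorphic by the implicit function theorem, and $\tilde g=-g(\tau+\tilde g)$ determines its coefficients inductively.

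**Lemma 3.** *The functions $c,\nu,\eta,x-\tau,A$ are graded in the variable $\tau$, and*
$$c^\sharp=\nu^\sharp=A^\sharp=1,\qquad \eta^\sharp=T,\qquad (x-\tau)^\sharp=iT .$$

*Proof.* Uniqueness of the local branch gives $c(-\varepsilon)=c(\varepsilon)$ and $h(-\varepsilon,\xi+\pi)=h(\varepsilon,\xi)$. This is the parity condition on frequencies.

By induction, the coefficient of $\varepsilon^r$ in (1) shows that $(|D|-1)h_r$, and therefore $h_r$, has degree at most $r$. Since $\|h_r\|_{H^1}\le C^{r}$, the series for $h$ and $|D|h$ converge in a complex strip when $\varepsilon$ is small. Hence $h$, $x-\xi$, $J|_{\zeta=0}$, $\nu$ and $\tau-\xi$ are graded in $\xi$. Inverting $\tau(\xi)$ gives gradedness in $\tau$. The spatial constants $c,\nu$ have top symbol $1$.

The function $x+i\eta-\xi$ is $O(\varepsilon)$ and has no positive frequencies in $\xi$. Its top symbol therefore vanishes in $\xi$, and so also in $\tau$. By (2),
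$$\xi_\tau=\frac{c}{\nu J}=\frac{c^2-2\eta}{c\nu},\qquad x_\tau^2+\eta_\tau^2=J\xi_\tau^2=\frac{c^2-2\eta}{\nu^2}.$$
Taking top symbols gives $(x_\tau+i\eta_\tau)^\sharp=1-2\eta^\sharp$, and then $(x_\tau-i\eta_\tau)^\sharp=1$.

Subtracting yields $\theta\eta^\sharp=\eta^\sharp$. Since $\eta=\varepsilon\cos\tau+O(\varepsilon^2)$, we get $\eta^\sharp=T$. Hence $x_\tau^\sharp=1-T$ and $(x-\tau)^\sharp=iT$. Finally, $A^\sharp=(1-T)/(1-T)=1$. ∎

For small $\varepsilon$, flatten the fluid by
$$(\tau,\zeta)\mapsto\big(\tau+e^\zeta(x(\tau)-\tau),\ \zeta+e^\zeta\eta(\tau)\big),\qquad\zeta<0,$$
and identify $H^r_k$ with the periodic space by factoring out $e^{ik\tau}$. The form in (6) becomes polynomial in $(k,\alpha)$, with coefficients analytic in $\varepsilon$ with values in $L^\infty$. Thus $N$ and $L(i\sigma)$ are jointly analytic in all parameters.

Put $e_j=e^{ik_j\tau}$. Call an operator $K=\sum\varepsilon^rK_r$ *graded* if
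$$K_re_j\in\operatorname{span}\{e_{j-r},e_{j-r+2},\dots,e_{j+r}\}\quad\text{for all }j,r.$$
Products of graded operators are graded. For $n\ge j\ge0$, let $K^\sharp_{nj}$ be $2^{n-j}$ times the coefficient of $e_n$ in $K_{n-j}e_j$. This lower triangular matrix acts on $\mathbb C[[T]]$ by $K^\sharp T^j=\sum_nK^\sharp_{nj}T^n$. Comparing highest frequencies shows that, for graded $f,g$ and $j\ge0$,

$$K(e_jf)=e_jg\quad\Longrightarrow\quad K^\sharp(T^jf^\sharp)=T^jg^\sharp.\tag{9}$$

**Lemma 4.** *$N$ is graded, and $N^\sharp=\operatorname{diag}(\Omega_j)-R$, where $R$ is the strictly lower triangular matrix (4).*

*Proof.* The function $e^{ik_jx+\Omega_jz}$ is an exact decaying solution of $\Delta\varphi=\alpha^2\varphi$. Hence

$$N(e_jg_j)=e_j\,(\Omega_jx_\tau-ik_j\eta_\tau)\,g_j,\qquad g_j=\exp\big(ik_j(x-\tau)+\Omega_j\eta\big).\tag{10}$$

Here $g_j=1+O(\varepsilon)$ is graded. The coefficient of $\varepsilon^r$ in (10) expresses $N_re_j$ in terms of $N_0,\dots,N_{r-1}$. Induction on $r$ shows that $N$ is graded, with $N_0e_j=\Omega_je_j$.

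Set $d_j=\Omega_j-k_j$ and $f_j=\Omega_j+k_j$, so that $d_jf_j=\alpha^2$. Let
$$\psi_j=T^jg_j^\sharp=T^je^{d_jT},\qquad \kappa=k+\theta=\operatorname{diag}(k_j).$$
By (9), (10) and Lemma 3, and by direct differentiation,
$$N^\sharp\psi_j=(\Omega_j-d_jT)\psi_j,\qquad \kappa\psi_j=(k_j+d_jT)\psi_j .$$
So $F=N^\sharp+\kappa$ satisfies $F\psi_j=f_j\psi_j$, and
$$(F^2-2\kappa F)\psi_j=f_j(f_j-2k_j-2d_jT)\psi_j=\alpha^2(1-2T)\psi_j .$$
Because $\psi_j=T^j(1+O(T))$, a lower triangular matrix is determined by its values on the $\psi_j$. We obtain the Riccati equation

$$F^2-2\kappa F=\alpha^2(1-2T).\tag{11}$$

Write $F=\operatorname{diag}(f_j)-R$, with $R$ strictly lower triangular. For $n>j$, the $(n,j)$ entry of (11) is
$$(f_n+f_j-2k_n)R_{nj}=2\alpha^2\delta_{n,j+1}+(R^2)_{nj}.$$
Since $f_n+f_j-2k_n=\Omega_n+\Omega_j-(n-j)$, this is (4). ∎

By (7), $L(i\sigma)$ is graded. Since $(A^{-1})^\sharp=1$, its differential part contributes nothing to $L^\sharp$ below the diagonal. Therefore

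$$L(i\sigma)^\sharp_{nj}=R_{nj}>0\qquad(n>j\ge0).\tag{12}$$

## 4. Proof of Theorem 1

**Lemma 5.** *On $\mathcal M_p$, the number $\Delta_j$ has the sign of $j(p-j)$ for every $j\in\mathbb Z$.*

*Proof.* Let $q(r)=r^4-(r+\sigma_*)^2-\alpha^2$. At $r=k_j-\sigma_*=j-\omega_0$ we have
$$q(r)=-\Delta_j\,(r^2+\Omega_j).$$
The choices $j=0$ and $j=p$ give the roots $-\omega_0$ and $\omega_p$. Put $\delta=\omega_p-\omega_0$. Comparing the coefficients of $r^3$ and $r^2$ gives
$$q(r)=(r+\omega_0)(r-\omega_p)\Big[\big(r+\tfrac\delta2\big)^2+\frac{p^2+2\delta^2-4}{4}\Big].$$
The bracket is positive unless $p=2$ and $\delta=0$. That case would give $\omega_0=\omega_2=1$, hence $k=-1$ and $\alpha=0$, which is excluded. The first two factors have product $j(j-p)$. ∎

Every term in (5) is therefore positive, so $b_p>0$.

At the base point $(\sigma_*,k_*,\alpha_*,0)$ we have $Le_j=-\Delta_je_j$. By Lemma 5 the kernel is spanned by $e_0$ and $e_p$. Let $S(\sigma,k,\alpha,\varepsilon)$ be the $2\times2$ Schur complement, indexed by $\{0,p\}$.

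For real parameters, $L(i\sigma)$ is Hermitian. Since the wave is even, it also commutes with $v(\tau)\mapsto\overline{v(-\tau)}$, which fixes each $e_j$. So $S$ is real symmetric for real parameters, and $S_{0p}=S_{p0}$ identically.

Write $L=M+V$, where $M=L|_{\varepsilon=0}=\operatorname{diag}\big((k_j-\sigma)^2-\Omega_j\big)$. The Neumann series gives
$$S=\Pi M\Pi+\sum_{n\ge0}\Pi V(-M^{-1}\Pi^\perp V)^n\Pi .$$
All terms are graded. Hence $S_{00}$ and $S_{pp}$ are even in $\varepsilon$, and $S_{p0}=\varepsilon^p\gamma$ with $\gamma$ analytic and even in $\varepsilon$.

To raise the index by $p$ at total order $\varepsilon^p$, each factor $V_r$ must raise it by exactly $r$. So only increasing paths from $0$ to $p$ contribute. By (12), a step $j\to n$ has weight $2^{-(n-j)}R_{nj}$. At the base point, an intermediate index $j$ has weight $1/\Delta_j$. Thus

$$S_{p0}=\varepsilon^p\gamma,\qquad \gamma(\sigma_*,k_*,\alpha_*,0)=2^{-p}\Gamma_p>0.\tag{13}$$

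By the implicit function theorem,
$$S_{00}=u_0(\sigma-\sigma_0),\qquad S_{pp}=-u_p(\sigma-\sigma_p).$$
Here $\sigma_0=k+\omega_0+O(\varepsilon^2)$ and $\sigma_p=k+p-\omega_p+O(\varepsilon^2)$ are real-analytic in $(k,\alpha,\varepsilon^2)$. The analytic factors $u_0,u_p$ equal $2\omega_0,2\omega_p$ at the base point. Put
$$\sigma_{\rm av}=\tfrac12(\sigma_0+\sigma_p),\qquad \rho=\tfrac12(\sigma_0-\sigma_p),\qquad g=\gamma^2/(u_0u_p).$$
Then $g=b_p^2$ at the base point, and $\det S=0$ is equivalent to
$$(\sigma-\sigma_{\rm av})^2-\rho^2+tg=0,\qquad t=\varepsilon^{2p}.$$

Treat $t$ as an independent variable. By Weierstrass preparation, the left side equals $W\cdot\big((\sigma-\Sigma)^2+q_0\big)$, where $W\neq0$ and $\Sigma,q_0$ are real-analytic in $(k,\alpha,\varepsilon^2,t)$. At $t=0$, uniqueness gives $W=1$, $\Sigma=\sigma_{\rm av}$ and $q_0=-\rho^2$. Thus $q_0=-\rho^2+tq_1$ with $q_1$ analytic.

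Differentiating in $t$ at the base point gives $q_1=b_p^2$ there. Set $B=\sqrt{q_1}$ and restore $t=\varepsilon^{2p}$. With $\lambda=i\sigma$, the eigenvalue equation becomes
$$(\lambda-i\Sigma)^2=\varepsilon^{2p}B^2-\rho^2 .$$

Instability is therefore equivalent to $|\rho|<|\varepsilon|^pB$. At the base point,
$$\partial_\alpha\rho=\tfrac14\alpha_*(\omega_0^{-3}+\omega_p^{-3})>0.$$
For $k=k_*$ and small $\varepsilon\ne0$, both functions $\rho\pm|\varepsilon|^pB$ are strictly increasing in $\alpha$ and vanish at points $\alpha_*+O(\varepsilon^2)$. Between these two zeros, $B$ and $\partial_\alpha\rho$ differ from their base values by $O(\varepsilon^2)$, and $\rho$ vanishes once. The stated length and maximal growth rate follow. ∎

## 5. Proof of Theorem 2

We show that a one-dimensional kernel of $L(0)$ forces instability. By (13), such kernels occur at small amplitude. We then continue them along the branch.

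### Analyticity along the branch

Let $t$ be a local analytic parameter of the global branch, increasing with $s$. Near $s=0$ take $t=\varepsilon$. We first check that $t\mapsto h$ is analytic in every $H^r$. Equation (1) reads
$$|D|h=\frac{h+Q(h,h)}{c^2-2h},$$
where the bilinear operator $Q$ has symbol $\frac12(|j+l|-|j|-|l|)$. This symbol has modulus at most $\min(|j|,|l|)$. Since $\sum|l|^{1/4}|\hat h(l)|\le C\|h\|_{H^1}$, Young's inequality shows that $Q:H^r\times H^r\to H^{r-3/4}$ is bounded for $r\ge1$. Also $c^2-2h>0$ by (2). So analyticity in $H^r$ implies analyticity in $H^{r+1/4}$, and the claim follows by iteration.

Fix $k\in\{0,\frac12\}$ and put $\beta=\alpha^2$. In conformal coordinates,

$$\langle L(0)v,v\rangle=\int w|v_\xi|^2\,d\xi-E,\qquad E=\iint\big(|\nabla\varphi_v|^2+\beta J|\varphi_v|^2\big)\,d\xi\,d\zeta,\tag{14}$$

where $w=U^2/(ax_\xi)$. The functions $w$ and $J$ are analytic in $t$ with values in $L^\infty$. They are bounded below by positive constants, locally uniformly in $t$. Hence $L(0)$ is analytic in $(\beta,t)$, and by (8)

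$$\partial_\beta\langle L(0)v,v\rangle=-\iint J|\varphi_v|^2<0\qquad(v\ne0).\tag{15}$$

For a given wave, call $\beta>0$ *critical* if $\ker L(0)\ne0$, and *simple* if this kernel has dimension one. The set of critical pairs $(\beta,s)$ is closed in $(0,\infty)\times[0,\infty)$.

### Three lemmas

**Lemma 6.** *If $\beta_0$ is simple, then every neighbourhood of $\beta_0$ contains a nonempty open interval of $\beta$ on which (3) has a real positive eigenvalue.*

*Proof.* Since $2k\in\mathbb Z$, complex conjugation preserves $H^1_k$. It commutes with $L(\lambda)$ for real $\lambda$. So the scalar Schur complement $S(\lambda,\beta)$ at $(0,\beta_0)$ is real for real arguments.

By (15), $\partial_\beta S(0,\beta_0)\ne0$. Thus there is a real-analytic function $\beta(\lambda)$ with $\beta(0)=\beta_0$ and $S(\lambda,\beta(\lambda))=0$. It is nonconstant, because eigenvalues are isolated (Lemma 2). The image of any small interval $0<\lambda<\lambda_1$ therefore contains an open interval. ∎

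**Lemma 7.** *Suppose $\dim\ker L(0)=d\ge1$ at $(\beta,t)=(\beta_0,0)$. There are real-analytic functions $r_1,\dots,r_d$ with $r_i(0)=\beta_0$ such that, for real $(\beta,t)$ near $(\beta_0,0)$,*
$$\dim\ker L(0)=\#\{i:\ r_i(t)=\beta\}.$$

*Proof.* Let $S(\beta,t)$ be the $d\times d$ Schur complement. By (15), $\partial_\beta S$ is negative definite at the base point. So $\det S(\cdot,0)$ vanishes there to order exactly $d$. Moreover $\operatorname{Re}\langle\partial_\beta S\,\chi,\chi\rangle<0$ for all $\chi\ne0$ on a complex neighbourhood of the base point.

For real $t$ and $\beta=\beta_1+i\beta_2$ with $\beta_2\neq0$,
$$\operatorname{Im}\langle S(\beta,t)\chi,\chi\rangle=\int_0^{\beta_2}\operatorname{Re}\langle\partial_\beta S(\beta_1+ir,t)\chi,\chi\rangle\,dr\ne0 .$$
Hence the Weierstrass polynomial of $\det S$ has only real roots for real $t$.

Rellich's theorem [10] states that if a monic polynomial has coefficients real-analytic in one real parameter and has only real roots, then its roots can be labelled locally as real-analytic functions. This gives the $r_i$.

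Finally, at any nearby real root, $S$ is Hermitian and the compression of $\partial_\beta S$ to $\ker S$ is definite. So the multiplicity of that root equals $\dim\ker S$. ∎

**Lemma 8.** *On any compact interval of an analytic parameter $t$ there is a constant $C$ such that every curve $\beta(t)\ge1$ of simple values satisfies $|\beta'|\le C\beta$.*

*Proof.* Let $v$ span the kernel, and write $\varphi=\varphi_v$. All norms are $L^2$ norms. By (14), $E=\int w|v_\xi|^2$, so $\|v_\xi\|^2\le CE$. Differentiating the scalar equation $S(\beta(t),t)=0$ and using (8) gives
$$\beta'\iint J|\varphi|^2=\int(\partial_tw)|v_\xi|^2-\beta\iint(\partial_tJ)|\varphi|^2 .$$
It thus suffices to prove $E\le C\beta\|\varphi\|^2$.

The function $\varphi$ minimizes the energy among extensions of $v=\sum v_je^{ik_j\xi}$. Comparison with $\sum v_je^{ik_j\xi+\Omega_j\zeta}$ gives
$$E\le C\sum\Omega_j|v_j|^2\le C\|v\|\|v_\xi\|+C\alpha\|v\|^2\le C\|v\|E^{1/2}+C\alpha\|v\|^2 .$$
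As $\alpha\ge1$, it follows that $E\le C\alpha\|v\|^2$. The trace inequality gives $\|v\|^2\le2\|\varphi\|\|\varphi_\zeta\|\le2\|\varphi\|E^{1/2}$. Hence $E^{1/2}\le C\alpha\|\varphi\|$, as required. ∎

### Continuation

Let $p\ge3$ with $p/2\in k+\mathbb Z$, and put
$$\beta_p=p^2(p^2-4)/16 .$$
Then $(-p/2,\sqrt{\beta_p})\in\mathcal M_p$ and $\sigma_*=0$. Call a continuous function $\beta:[0,s_1]\to(0,\infty)$, with $0<s_1\le\bar s$, an *admissible path* if $\beta(0)=\beta_p$ and $\beta(s)$ is simple for all but finitely many $s$.

*Step 1: an admissible path exists for small $s_1$.* Lemma 7 at $(\beta_p,0)$ gives a curve of critical values $r_1(\varepsilon)$. By (13), the $2\times2$ Schur complement of Section 4 is a nonzero matrix at $\sigma=0$, $\alpha^2=r_1(\varepsilon)$ for small $\varepsilon>0$. Its kernel therefore has dimension at most one. So $r_1(\varepsilon)$ is simple.

*Step 2: admissible paths stay in a compact interval.* Divide $[0,\bar s]$ into finitely many compact intervals, each lying in one analytic chart. By Lemma 7, an admissible path is analytic in the local parameter except at finitely many points. Integrating Lemma 8 gives a constant $C_0$, independent of $p$ and of the path, such that $|\log(\beta(s)/\beta_p)|\le C_0$ as long as $\beta\ge1$.

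Choose $p_0$ so that $\beta_p>e^{C_0}$ for $p\ge p_0$. Then the path never reaches $1$, and so it stays in
$$I_p=[e^{-C_0}\beta_p,\ e^{C_0}\beta_p].$$

*Step 3: some admissible path reaches $\bar s$.* Let $s_*\in(0,\bar s]$ be the supremum of the endpoints of admissible paths. Take an analytic parameter $t$ with $t=0$ at $s_*$.

By Lemma 7, there are finitely many critical values in $I_p$ at $t=0$. Apply that lemma at each of them. By closedness and compactness, for some $t_0>0$ every critical value in $I_p$ with $|t|\le t_0$ lies on one of the resulting curves $r_i(t)$. Decrease $t_0$ so that any two of these analytic curves either coincide identically or differ for all $0<|t|\le t_0$.

By the definition of $s_*$, some admissible path is defined and simple at a parameter $t_1\in(-t_0,0)$. Its value there is $r_i(t_1)$ for exactly one index $i$. This $r_i$ coincides identically with none of the other curves, so $r_i(t)$ is simple for $0<|t|\le t_0$.

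Follow the given path up to $t_1$, and then follow $r_i$. The new path is admissible and reaches $s_*$. It also passes $s_*$ if $s_*<\bar s$. Hence $s_*=\bar s$, and there is an admissible path on $[0,\bar s]$.

*Conclusion.* Let $\mathcal E_p$ be the finite set where this path is not simple. At every other $s\in[0,\bar s]$, Lemma 6 gives an interval of instability arbitrarily close to $\beta(s)\in I_p$. Since $\beta_p$ is comparable to $p^4$, this proves the main assertion.

Statement 1 follows by taking $k=0$ and one even $p\ge p_0$. Statement 2 follows by removing the countable union of the sets $\mathcal E_p$ over all $\bar s\in\mathbb N$ and all even $p\ge p_0(\bar s)$. ∎
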